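\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{question1}{Question 1}
\newtheorem*{question2}{Question 2}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\U}{\mathcal{U}}

\title{On robust non-uniform hyperbolicity without dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a criterion for a conservative diffeomorphism to have, robustly, a Bernoulli component of almost full volume with non-zero Lyapunov exponents. The criterion is an integral condition and requires no dominated splitting. As an application, on every closed manifold of dimension at least three, every isotopy class of conservative diffeomorphisms contains a $C^\infty$-open set in which such a component coexists with a positive volume set of invariant tori.
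\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$ with a volume form, and let $m$ be the induced probability measure. We write $\Diff^r_m(M)$ for the space of $C^r$-diffeomorphisms that preserve the volume form, with the $C^r$-topology. The Lyapunov exponents measure how chaotic such a system is. By Pesin's formula \cite{pesin77}, when $r\geq 2$ the metric entropy $h_m(f)$ is the integral of the sum of the positive exponents. Two basic problems are to know which manifolds carry diffeomorphisms with non-zero exponents, and to know when this behavior survives perturbation.

\begin{definition}
Let $\eta>0$. A diffeomorphism $f\in\Diff^2_m(M)$ is \emph{$\eta$-Bernoulli} if there is an invariant set of measure larger than $1-\eta$ on which all Lyapunov exponents are non-zero and on which $f$ is Bernoulli for the normalized volume.
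\end{definition}

The first problem was solved by Katok \cite{katok} for surfaces and by Dolgopyat and Pesin \cite{dp} in higher dimensions: every manifold carries a Bernoulli diffeomorphism with non-zero exponents. Their constructions give no information about nearby systems.

The known answers to the second problem use a \emph{dominated splitting}. This is a non-trivial invariant decomposition $TM=E\oplus F$ such that some iterate of $Df$ stretches each unit vector of $F$ at least twice as much as each unit vector of $E$ at the same point. It exists for Anosov diffeomorphisms, for the partially hyperbolic systems of \cite{acw2}, for the example of Tahzibi \cite{tahzibi} and in the criteria of Obata \cite{obata}. In the $C^1$-topology it cannot be avoided. Building on \cite{bv}, Avila, Crovisier and Wilkinson proved that a diffeomorphism has $C^1$-robustly positive metric entropy if and only if it has a dominated splitting, and that $C^1$-generically positive entropy implies ergodicity \cite{acw1}.

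In high regularity one expects a different picture, in which non-uniform hyperbolicity persists next to quasi-periodic motion. This is the coexistence problem, discussed in \cite{acw1} and \cite{pesin07}. For the disc, Herman \cite{herman} asked whether positive metric entropy holds on some open set. There are examples of coexistence, see \cite{przytycki}, \cite{hpt} and \cite{bt}, but they depend on special structures, such as saddle connections, that perturbations destroy. Recently, a preprint of OpenAI \cite{openai} proved that the standard map has positive metric entropy for all large parameters, see also \cite{slijepcevic}. These two works concern the standard family in dimension two. In dimension $d\geq3$, to our knowledge, no open set of diffeomorphisms with positive metric entropy and without dominated splitting was known.

A related result is Obata's criterion \cite{obata}. It says that an Anosov diffeomorphism may be deformed on a set of small volume, and not only on small balls, and remain stably Bernoulli. One needs an integral condition, together with domination and chain-hyperbolicity. We show that, for a suitable Anosov diffeomorphism, an integral condition alone keeps the conclusion on almost all of the manifold.

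\begin{theorema}
For every $d\geq 3$ there is an Anosov diffeomorphism $g_0\in\Diff^\infty_m(\T^d)$ such that for every $\eta>0$ there is $\delta>0$ with the following property. Let $f\in\Diff^6_m(\T^d)$ coincide with $g_0$ outside a closed set $B$. Let $K\geq 1/\delta$ bound the derivatives of orders $1$ to $6$ of $f$ and $f^{-1}$, and let $B'$ be the $1/K$-neighborhood of $B$. If
\begin{equation}\label{hyp}
m(B')\log K<\delta,
\end{equation}
then every $f'$ in a neighborhood of $f$ in $\Diff^6_m(\T^d)$ is $\eta$-Bernoulli and satisfies $h_m(f')>h_m(g_0)-\eta$.
\end{theorema}

Nothing else is assumed about $f$ inside $B$. It may send unstable directions to stable ones, and it need not be homotopic to $g_0$. This freedom allows us to move the construction to any manifold.

\begin{theoremb}
Let $d\geq 3$ and $\eta>0$. Every isotopy class in $\Diff^\infty_m(M)$ contains a non-empty open set of diffeomorphisms $f$ such that:
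\begin{enumerate}
\item $f$ is $\eta$-Bernoulli;
\item $f$ has a positive volume set of invariant tori of codimension one, on which all Lyapunov exponents vanish.
\end{enumerate}
In particular, these diffeomorphisms have positive metric entropy, are not ergodic and admit no dominated splitting.
\end{theoremb}

Theorem B solves the coexistence problem, in its robust form, in every dimension $d\geq3$. It is a robust version of the theorem of Dolgopyat and Pesin, up to a set of arbitrarily small volume. It also shows that both results of \cite{acw1} quoted above fail in the $C^\infty$-topology on every such manifold.

Let us describe the proof. In \cite{obata}, the integral condition gives points with a good future and points with a good past. At Pliss times these points have plaques of uniform size, as in \cite{abv}. Domination implies that almost every point is good on at least one side, and the uniform plaques then join all points in a single Bernoulli component. We adapt this last step. The main part of our proof consists of two estimates.
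\begin{itemize}
\item The uniform plaques make past and future almost independent. Hence the measure of the points that are bad on both sides is quadratically small (corollary \ref{product}).
\item A good past is very unlikely to be cancelled by a good future (proposition \ref{tangency}). The reason is that, for our model, the unstable direction is much smoother than the stable one.
\end{itemize}
Together they give an inequality $\mathfrak d\leq C\mathfrak d^2+o(1)$ for the average loss of expansion $\mathfrak d$.

The closest earlier argument is that of \cite{openai}. It also follows a loss of expansion, and it uses a cancellation estimate, proved scale by scale, together with a product estimate across expanding orbit segments. Our two estimates are counterparts of those. The proofs are different. The cancellation estimate of \cite{openai} relies on the explicit form of the sine, and the conclusion is reached through limit measures on rescaled distance arrays. Here the obstruction is the lack of smoothness of an Anosov bundle, a phenomenon studied in \cite{hw}, and it withstands all perturbations. We use no result from \cite{openai}.

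Our argument needs $d\geq 3$, and it produces exactly one positive exponent. We end with two questions.

\begin{question1}
Does theorem B hold with any prescribed number of positive exponents between $1$ and $d-1$?
\end{question1}

\begin{question2}
On a symplectic manifold of dimension at least four, is there always an open set of symplectomorphisms with positive metric entropy? Invariant tori do not separate the manifold in this case.
\end{question2}

\section{Preliminaries}

\subsection{Three classical theorems}

\begin{theorem}[Pesin \cite{pesin77}]\label{pesin}
Let $f\in\Diff^2_m(M)$ have an invariant set of positive measure on which all exponents are non-zero and all the iterates of $f$ are ergodic. Then $f$ is Bernoulli on this set.
\end{theorem}

\begin{theorem}[Moser \cite{moser}, see also \cite{dm}]\label{moser}
Suppose that two smooth volume forms agree outside a compact subset of a connected open set $W$, and give $W$ the same volume. Then a diffeomorphism supported in $W$, and isotopic to the identity there, carries one to the other. For a fixed compact subset, it can be taken $C^\infty$-close to the identity if the forms are $C^\infty$-close.
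\end{theorem}

\begin{theorem}[Cheng--Sun, Herman, Xia; see \cite{cs}, \cite{xia}, \cite{yoccoz}]\label{kam}
Let $I$ be a compact interval and let $\omega:I\to\R^{d-1}$ be smooth, with $\omega',\dots,\omega^{(d-1)}$ linearly independent at every point. Consider a smooth volume preserving embedding of $\T^{d-1}\times I$ into $\T^{d-1}\times\R$ that has zero flux and is $C^\infty$-close enough to $(\theta,y)\mapsto(\theta+\omega(y),y)$. It has a positive volume set of invariant tori. They are graphs over $\T^{d-1}$, and the dynamics on each one is smoothly conjugate to a translation.
\end{theorem}

Zero flux means that the signed volume between a horizontal torus and its image vanishes.

\subsection{The Anosov model}

The following proposition is proved in section \ref{example}.

\begin{proposition}\label{model}
Let $d\geq3$. For arbitrarily large $\lambda$ there are an inner product on $\R^d$, a unit vector $v^u$ and an Anosov diffeomorphism $g=g_0\in\Diff^\infty_m(\T^d)$ with the following properties, where $\mu=\lambda/(d-1)$.
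\begin{enumerate}
\item[(G1)] The bundle $E^u$ is one dimensional. The bundles $E^u$ and $E^s$ make angles smaller than $1/(100d)$ with $v^u$ and $(v^u)^\perp$, respectively.
\item[(G2)] At every point, $J:=\|Dg|_{E^u}\|>e^{\lambda-1}$, $\|Dg|_{E^s}\|<1$ and
\[
\|Dg\|<e^{\lambda+1},\qquad \|\Lambda^2Dg\|<e^{\lambda-\mu+1},\qquad \|Dg^{-1}\|<e^{\mu+1}.
\]
\item[(G3)] No $C^2$-curve transverse to $E^s$ carries a nowhere vanishing $C^2$-vector field tangent to $E^s$.
\end{enumerate}
\end{proposition}

\noindent\emph{Conventions.} The constants in the notation $O(\cdot)$ depend only on $d$. We fix $\lambda$ much larger than all of them. Notice that $\mu\leq\lambda/2$. The letters $C$ and $c$ denote positive constants that may depend on $g_0$ and on constants fixed earlier, but never on $f$, $B$, $K$ or the length of an orbit segment. We write $a\asymp b$ if $c\leq a/b\leq C$. We write $o(1)$ for a quantity that tends to $0$ with $\delta$, uniformly in the same data.

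Let $\U$ be a small neighborhood of $g_0$ in $\Diff^6_m(\T^d)$ on which (G1) and (G2) hold. For $g\in\U$ we write $E^u$, $E^s$, $J$ for the objects associated with $g$. They are equicontinuous for $g\in\U$, and continuous in $g$. We will shrink $\U$ once, using the following lemma.

\begin{lemma}\label{hole}
Given $C_0$, there are an integer $b\geq 20$ and a choice of $\U$ with the following property. Let $g\in\U$, let $\sigma$ be a curve defined on an interval of length one and let $E$ be a vector field along $\sigma$. Suppose that their derivatives up to order three, and $|E|$, are at most $C_0$. Suppose that $|\sigma'|$, $|E|$ and $\angle(\sigma',E^s)$ are at least $1/C_0$. Then $\mathrm{dist}(E,E^s)>1/b$ on the whole of one of the $b$ equal subintervals.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $b\to\infty$ and $g\to g_0$. A subsequence of the curves and fields converges in the $C^2$-topology. The limit contradicts (G3).
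\end{proof}

\subsection{Deformations and the defect of an orbit}

We say that $f$ is a \emph{$\delta$-deformation} of $g\in\U$ if it satisfies the hypothesis of theorem A with $g$ in the place of $g_0$. Fix such a pair, with $\delta$ small, and put $\ell=\lceil\log K\rceil$. Then $1/\ell=o(1)$ and $\ell\, m(B')=o(1)$. Let $\beta:\T^d\to[0,4\ell]$ be a $4\ell K$-Lipschitz function equal to $4\ell$ on $B$ and to $0$ outside $B'$.

Let $|\cdot|_*$ be the continuous metric that agrees with the flat one on $E^u$ and on $E^s$, and makes these bundles orthogonal. It is within a factor $2$ of the flat metric, and $\|Dg\|_*=J$. Singular values $s_1\geq s_2\geq\cdots$ and singular vectors always refer to this metric.

A \emph{mixed orbit} is a sequence $x_{t+1}=F_t(x_t)$ in which each $F_t$ is $f$ or $g$. Put $\beta_t=\beta(x_t)$ if $F_t=f$, and $\beta_t=0$ if $F_t=g$. Put $A_t=DF_t(x_t)$ and $A_{i,j}=A_{j-1}\cdots A_i$. The \emph{defect} of the orbit between the times $i\leq j$ is
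\[
\Delta(i,j)=\sum_{i\leq t<j}\big(\log J(x_t)+\beta_t\big)-\log\|A_{i,j}\|_*.
\]
Unless another mixed orbit is specified, we use the $f$-orbit of $x=x_0$.

Since $\log\|A_t\|_*\leq\log J(x_t)+\beta_t/2$, we have
\begin{equation}\label{D1}
\Delta(i,k)\geq\Delta(i,j)+\Delta(j,k),\qquad \Delta(i,j)\geq\tfrac12\sum_{i\leq t<j}\beta_t .
\end{equation}
The defect vanishes on an interval where all the $\beta_t$ vanish. Adding the step $t$ at either end of an interval increases the defect by at most $C+2\beta_t$. Writing $k=j-i$ and $\Delta=\Delta(i,j)$, and taking products over $i\leq t<j$, we obtain from (G2) that
\begin{equation}\label{D2}
\begin{gathered}
\prod\|A_t\|\leq e^{(\lambda+1)k+2\Delta},\quad
\prod\|\Lambda^2A_t\|\leq e^{(\lambda-\mu+1)k+2\Delta},\quad
\prod\|A_t^{-1}\|\leq e^{(\mu+1)k+2\Delta},\\
s_1(A_{i,j})\geq e^{(\lambda-1)k-\Delta},\qquad
\frac{s_2(A_{i,j})}{s_1(A_{i,j})}\leq Ce^{-(\lambda+\mu-3)k+4\Delta}.
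\end{gathered}
\end{equation}

We need three facts about the defect. The first is a form of Pliss' lemma, and holds for any non-negative superadditive function of intervals.

\begin{lemma}\label{pliss}
Let $\kappa>0$. The number of $t\in[0,n]$ such that $\Delta(i,t)>\kappa(t-i)$ for some $i\in[0,t)$ is at most $\Delta(0,n)/\kappa$. The same holds for intervals to the right of $t$.
\end{lemma}

\begin{proof}
Take the largest such $t$ and a corresponding $i$, discard $(i,t]$, and repeat. The discarded intervals are disjoint and cover all these times. Their defects add up to at most $\Delta(0,n)$.
\end{proof}

Let $\xi^+_j$ be the unit vector most expanded by $A_{0,j}$. Let $\xi_j^-$ be the normalized image of the vector most expanded by $A_{-j,0}$. Both are vectors at $x_0$, defined up to sign, and
\begin{equation}\label{junction}
\|A_{-i,j}\|_*\geq\|A_{-i,0}\|_*\,\|A_{0,j}\|_*\,|\langle\xi_i^-,\xi_j^+\rangle_*|.
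\end{equation}
If the steps involved avoid $B$, then $\xi_j^\pm$ spans $E^u$.

\begin{lemma}\label{angle}
If $\Delta(0,j)\leq j$ for $k\leq j\leq n$, then $\angle(\xi^+_k,\xi^+_n)\leq Ce^{-\lambda k}$. The same holds for $\xi^-$ if $\Delta(-j,0)\leq j$ for these $j$.
\end{lemma}

\begin{proof}
For a unit vector $u\perp\xi_j^+$ we have
\[
s_1(A_{0,j+1})\,|\langle u,\xi^+_{j+1}\rangle_*|\leq|A_{0,j+1}u|_*\leq\|A_j\|_*\,s_2(A_{0,j}).
\]
By (\ref{D1}) and (\ref{D2}), the angle between $\xi^+_j$ and $\xi^+_{j+1}$ is at most $Ce^{-(\lambda+\mu-O(1))j}$. Sum over $j$. For $\xi^-$, use the adjoints.
\end{proof}

The next lemma is a case of the avalanche principle of Goldstein and Schlag \cite{gs}.

\begin{lemma}\label{glue}
Let $t_1\leq t_2\leq t_3\leq t_4$ with $t_3-t_2\geq C$. If $\Delta(t_1,t_3)+\Delta(t_2,t_4)\leq\lambda(t_3-t_2)/10$, then
\[
\Delta(t_1,t_4)\leq\Delta(t_1,t_3)+\Delta(t_2,t_4)+\log2 .
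\]
\end{lemma}

\begin{proof}
Let $P,Q,R$ be the three consecutive products, and use the metric $|\cdot|_*$. Put
\[
p=\frac{\|QP\|}{\|Q\|\|P\|}\geq e^{-\Delta(t_1,t_3)},\qquad
q=\frac{\|RQ\|}{\|R\|\|Q\|}\geq e^{-\Delta(t_2,t_4)},\qquad \tau=\frac{s_2(Q)}{s_1(Q)}.
\]
By (\ref{D2}), $\tau\leq pq/10$. Write $Q/\|Q\|=u\otimes\xi+Q'$, with $u,\xi$ unit vectors and $\|Q'\|=\tau$. Then $|P^*\xi|\geq(p-\tau)\|P\|$ and $|Ru|\geq(q-\tau)\|R\|$. Hence
\[
\|RQP\|\geq\big((p-\tau)(q-\tau)-\tau\big)\|R\|\|Q\|\|P\|\geq\frac{\|RQ\|\,\|QP\|}{2\|Q\|}.
\]
Take logarithms and use $\Delta(t_2,t_3)\geq0$.
\end{proof}

\subsection{Distortion}

For vectors $v\neq0$ and $e$, let $w(v,e)=\langle v,e\rangle/|v|^2$ in the flat metric. The distance from $e$ to the line $\R v$ is $|v\wedge e|/|v|$. For an invertible matrix $A$, expanding the inner product of bivectors gives
\begin{equation}\label{shear}
w(Av,Ae)-w(v,e)=\frac{\langle v\wedge e,\;v\wedge A^TAv\rangle}{|v|^2|Av|^2}.
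\end{equation}
The right hand side has modulus at most $\|A\|\|A^{-1}\|\,|v\wedge e|/|v|^2$.

For $\theta\in(0,1]$ and a scalar, vector or matrix function $\varphi$ on $[-1,1]$, put
\[
\|\varphi\|_\theta=\sum_{p=0}^5\frac{\sup|\varphi^{(p)}|}{p!\,\theta^p}.
\]
This norm is submultiplicative, and non-increasing in $\theta$. Let $\sigma$ be a curve with $\|\sigma'\|_\theta\leq\theta a$, where $a\leq1$. If the derivatives of $\Phi$ of orders $1$ to $5$ are bounded by $Q$, the chain rule gives
\begin{equation}\label{chain}
\|\Phi\circ\sigma-\Phi(\sigma(0))\|_\theta\leq CQa.
\end{equation}

Next, let $X_{t+1}=M_tX_t$ be functions on $[-1,1]$ with $\|M_t(0)\|\geq1$, and put $P_{i,t}=\prod_{i\leq l<t}\|M_l(0)\|$. The differences $Y_t=X_t-X_t(0)$ satisfy $Y_{t+1}=M_tY_t+(M_t-M_t(0))X_t(0)$. Thus, if $\sum_{i<t}\|M_i-M_i(0)\|_\theta\leq1/2$, then
\begin{equation}\label{duhamel}
\|Y_t\|_\theta\leq2P_{0,t}\|Y_0\|_\theta+2\sum_{i<t}P_{i,t}\,|X_i(0)|\,\|M_i-M_i(0)\|_\theta .
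\end{equation}

\begin{lemma}\label{crude}
Let $F_0,\dots,F_{k-1}$ be conservative diffeomorphisms and let $x_{i+1}=F_i(x_i)$. Let $G_i$ be matrix functions with $\|G_i(x_i)\|\geq1$. Suppose that $Q\geq k$ bounds the derivatives of orders $1$ to $5$ of all the $DF_i$ and $G_i$, and that $\prod_{i<k}\|DF_i(x_i)\|\leq R$, where $R\geq1$. Let $\sigma_0$ be an affine segment with $\sigma_0(0)=x_0$ and $|\sigma_0'|\leq\rho:=c/(Q^2R)$, and put $\sigma_{i+1}=F_i\circ\sigma_i$. Then any product of distinct factors $G_i\circ\sigma_i$ has norm $\|\cdot\|_1$ at most twice the product of the corresponding $\|G_i(x_i)\|$.
\end{lemma}

\begin{proof}
Suppose that $\|\sigma_i'\|_1\leq2R\rho$ for $i<t$. By (\ref{chain}), for these $i$ the functions $DF_i\circ\sigma_i$ and $G_i\circ\sigma_i$ differ from their values at $0$ by at most $1/(2k)$ in norm. Since $(1+1/(2k))^k<2$, this gives $\|\sigma_t'\|_1\leq 2R\rho$. The lemma follows by induction.
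\end{proof}

\section{Proof of theorem A}

Throughout this section $f$ is a $\delta$-deformation of $g\in\U$, and $\delta$ is small.

\subsection{Plaques of uniform size}

The set $B$ may cut every disc of unit size, so we cannot expect uniform invariant manifolds for $f$ itself. We avoid this difficulty by following $g$ for a short time.

The \emph{modified orbit} of $z$ is the mixed orbit with $z_0=z$ that uses $g$ for the steps $-\ell\leq t<\ell$, and $f$ for all the others. Write $\Delta_z$ for its defect. The map used at step $t$, and its inverse, have derivatives up to order $6$ bounded by $Ce^{|t|}$. Let
\[
\Omega=\{x: f^t(x)\notin B'\text{ for }|t|\leq100\ell\}.
\]
Then $m(\Omega)=1-o(1)$, and for $x\in\Omega$ the modified orbit is the $f$-orbit. In this subsection all orbits are modified orbits.

\begin{lemma}\label{shadow}
Suppose that $\Delta_x(0,j)\leq j/2$ and $d(z_j,x_j)\leq e^{-\mu j/2}$ for $0\leq j\leq n$. Then $\Delta_z(0,j)\leq j$ for $j\leq n$, and
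\begin{equation}\label{window}
\big|\Delta_z(\lceil j/10\rceil,j)-\Delta_x(\lceil j/10\rceil,j)\big|\leq o(1)\,j\qquad\text{for }\ell<j\leq n.
\end{equation}
The same statement holds for the past.
\end{lemma}

\begin{proof}
On the interval in (\ref{window}), the matrices $A_t$ of the two orbits differ by at most $Ce^{-(\mu/2-1)t}$. The product of the norms along $x$ exceeds the norm of the product by a factor at most $Ce^{O(j)}$, by (\ref{D2}). So the two products differ by at most $Ce^{-(\mu/20-O(1))j}$ times the norm of the first one, and their norms are comparable. The terms $\log J$ differ by $o(1)$ at each step, by equicontinuity. The terms $\beta_t$ vanish for $t<\ell$, and differ by at most $4\ell Ke^{-\mu t/2}=o(1)$ for $t\geq\ell$. This proves (\ref{window}).

For $j\leq\ell$ we have $\Delta_z(0,j)=0$. For $j>\ell$, induction and lemma \ref{glue}, applied to the times $0,\lceil j/10\rceil,\lfloor j/5\rfloor,j$, give $\Delta_z(0,j)\leq j/5+j/2+o(1)j+\log2\leq j$.
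\end{proof}

\begin{lemma}\label{fields}
There are $C$-Lipschitz maps $\zeta^\pm:\T^d\to v^u+(v^u)^\perp$, within $1/(10d)$ of $v^u$, with the following properties.
\begin{enumerate}
\item If $\Delta_z(0,j)\leq j$ for all $j\leq n$, then $|A_{0,j}e|\leq Ce^{-(\mu-O(1))j}|e|$ for all $j\leq n$ and $e\perp\zeta^+(z)$.
\item If $\Delta_z(-j,0)\leq j$ for all $j\leq n$, then $|A_{-j,0}^{-1}\zeta^-(z)|\leq Ce^{-(\lambda-O(1))j}$ for all $j\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal A_j(z)=A_{0,j}$ in the first case and $\mathcal A_j(z)=A_{-j,0}^T$ in the second. Let $S_n$ be the set of points that satisfy the corresponding hypothesis. Put
\[
v_j=\mathcal A_jv^u,\qquad \zeta_j=\mathcal A_j^Tv_j/|v_j|^2,
\]
so that $\langle\zeta_j,e\rangle=w(v_j,\mathcal A_je)$ and $\langle\zeta_j,v^u\rangle=1$.

On $S_j$, the vector $\xi_j^\pm$ is within $o(1)$ of $E^u$, by lemma \ref{angle} with $k=\ell$. Hence $|v_j|\geq c\|\mathcal A_j\|\geq ce^{(\lambda-2)j}$. By (\ref{shear}) and (\ref{D2}),
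\begin{equation}\label{incr}
|\zeta_{j+1}-\zeta_j|\leq Ce^{-(\lambda+\mu-O(1))j}\quad\text{on }S_{j+1}.
\end{equation}

We claim that $\zeta_{j+1}-\zeta_j$ is $Ce^{-(\mu-O(1))j}$-Lipschitz on $S_{j+1}$. Let $z\in S_{j+1}$. Apply lemma \ref{crude} to the future or past maps, with $Q=Ce^{O(j)}$ and $R=Ce^{(\lambda+O(1))j}$. Take for $G_i$ the factors of $\mathcal A_{j+1}$, and then their second exterior powers. Along a segment through $z$ of length $ce^{-(\lambda+O(1))j}$, the norms $|v_j|$ and $|v_{j+1}|$ change by a factor at most $2$. Moreover, the derivative of each factor in (\ref{shear}) is at most $Ce^{(\lambda+O(1))j}$ times the bound used for that factor in (\ref{incr}). This proves the claim for pairs of points within that distance. For the other pairs it follows from (\ref{incr}).

Extend $\zeta_{j+1}-\zeta_j$ from $S_{j+1}$ to a map $\T^d\to(v^u)^\perp$ with the same two bounds, up to a constant. This can be done coordinate by coordinate, by McShane's extension followed by a truncation. Let $\zeta^\pm$ be $v^u$ plus the sum of these extensions. It is $C$-Lipschitz, and
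\[
|\zeta^\pm-\zeta_j|\leq Ce^{-(\lambda+\mu-O(1))j}\quad\text{on }S_j .
\]
In the first case, for $e\perp\zeta^+$ we get
\[
|\mathcal A_je|\leq|\langle\zeta_j,e\rangle|\,|v_j|+|v_j\wedge\mathcal A_je|/|v_j|\leq Ce^{-(\mu-O(1))j}|e|.
\]
In the second case, $A_{-j,0}^{-1}\zeta_j=v_j/|v_j|^2$ and $\|A_{-j,0}^{-1}\|\leq e^{(\mu+3)j}$, which gives the stated bound.

Finally, $S_\ell=\T^d$ and the first $\ell$ steps are steps of $g$. So the two estimates with $j=\ell$ show that $(\zeta^+)^\perp$ and $\zeta^-$ are within $o(1)$ of $E^s$ and $E^u$. We conclude by (G1).
\end{proof}

\begin{proposition}\label{charts}
There is a family of at most $C$ charts $\Psi:I\times D\to\T^d$ with the following properties. Here $I\subset\R$ and $D\subset\R^{d-1}$ are balls of a fixed radius.
\begin{enumerate}
\item The charts are $C$-bi-Lipschitz, and every ball of radius $c$ lies in the image of one of them.
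\item If $\Delta_x(0,j)\leq j/2$ for $j\leq n$, and $x,z$ lie in the same \emph{vertical plaque} $\Psi(\{a\}\times D)$, then $d(z_j,x_j)\leq e^{-\mu j/2}$ for $0\leq j\leq n$.
\item The same holds for the past and the \emph{horizontal plaques} $\Psi(I\times\{a'\})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_{d-1}$ be an orthonormal basis of $(v^u)^\perp$. The Lipschitz vector fields $X_i=e_i-\langle\zeta^+,e_i\rangle v^u$ are orthogonal to $\zeta^+$.

Let $x$ be as in item 2. Consider a path starting at $x$, made of arcs of orbits of the fields $\pm X_i$, of total time $\tau$. As long as its $j$-th image has length at most $e^{-\mu j/2}$ for every $j\leq n$, lemma \ref{shadow} applies to its points. Lemma \ref{fields} then bounds that length by $C\tau e^{-(\mu-O(1))j}$. If $\tau$ is below a fixed constant, this is less than $\frac12e^{-\mu j/2}$. By continuity, the bound holds for the whole path. The same argument applies to the past and the orbits of $\zeta^-$.

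Use coordinates $(t,y)\in\R v^u\oplus(v^u)^\perp$ centered at any point. Let $y=Y(t,a')$ be the orbit of $\zeta^-$ through $(0,a')$. Let $(H(y,a),y)$ be the point reached from $(a,0)$ by following $X_1$ for time $y_1$, then $X_2$ for time $y_2$, and so on. On a small box of fixed size, Gronwall's inequality shows that $Y$ and $H$ are $\frac12$-Lipschitz in the first variable and $2$-bi-Lipschitz in the second. The system $t=H(y,a)$, $y=Y(t,a')$ has a unique solution $\Psi(a,a')$, which is Lipschitz in $(a,a')$ by the contraction principle. The inverse of $\Psi$ is obtained by following the flows backwards, so it is also Lipschitz. Two points in a vertical plaque are joined by a short path of at most $2d$ arcs as above. Choose the centers in a sufficiently dense finite set.
\end{proof}

Let $D^+(\kappa,n)$ be the set of points whose $f$-orbit satisfies $\Delta(0,j)>\kappa j$ for some $j\leq n$. Define $D^-(\kappa,n)$ in the same way with $\Delta(-j,0)$.

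\begin{corollary}\label{product}
Fix $\kappa\in(0,1/4]$. For all $n,n'$,
\[
m\big(D^-(\kappa,n)\cap D^+(\kappa,n')\big)\leq C\,m\big(D^-(\kappa/2,n)\big)\,m\big(D^+(\kappa/2,n')\big)+o(1).
\]
\end{corollary}

\begin{proof}
Let $x\in D^+(\kappa,n')\cap\Omega$, and let $j$ be the first time with $\Delta(0,j)>\kappa j$. Then $j>100\ell$, so $\Delta(0,j)\leq\kappa j+C+8\ell\leq j/2$. Since $\Delta(0,\lfloor j/5\rfloor)\leq\kappa j/5$, lemma \ref{glue} gives
\[
\Delta(\lceil j/10\rceil,j)\geq4\kappa j/5-\log2.
\]
Let $z$ be in the vertical plaque of $x$. By proposition \ref{charts} and (\ref{window}), $\Delta_z(\lceil j/10\rceil,j)>\kappa j/2$. This interval starts after time $\ell$, so it is a part of the $f$-orbit of $g^\ell(z)$. Therefore the whole plaque is contained in $g^{-\ell}(D^+(\kappa/2,n'))$.

Since $g$ preserves $m$, in each chart the projection of $D^+(\kappa,n')\cap\Omega$ to $I$ has measure at most $Cm(D^+(\kappa/2,n'))$. In the same way, the projection of $D^-(\kappa,n)\cap\Omega$ to $D$ has measure at most $Cm(D^-(\kappa/2,n))$. The intersection of the two sets lies in the product of the projections. Sum over the charts and add $1-m(\Omega)$.
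\end{proof}

\subsection{Deep tangencies are rare}

We return to $f$-orbits. For $\kappa>0$ define
\[
Z_n=\big\{x:\ \Delta(-n,0)\leq\kappa n,\quad\Delta(0,n)\leq\kappa n,\quad|\langle\xi_n^-,\xi_n^+\rangle_*|\leq e^{-\lambda n/4}\big\}.
\]

\begin{proposition}\label{tangency}
One can choose $\U$ and $\kappa\in(0,1/4]$ such that, for $\delta$ small and $n\geq1000\ell$, we have $m(Z_n)\leq Ce^{-cn}$.
\end{proposition}

\begin{proof}
The constants $r$, $b$ and $\kappa$ below are chosen in this order. Since $n$ is large, multiplicative constants can be absorbed in factors $e^{O(n)}$.

At each point of $Z_n$, one of the $d$ coordinate vectors $v$ of the torus satisfies $|\langle\xi^+_n,v\rangle_*|\geq c$. Fix $v$, and let $Z$ be the corresponding part of $Z_n$. Put $q=\lfloor n/20\rfloor$. Cut each circle parallel to $v$ into equal segments of length $\asymp e^{-\lambda q}$. By Fubini's theorem it suffices to show that $Z$ has relative measure at most $Ce^{-cn}$ in each such segment $I_0$. We may assume that $I_0$ contains a point $y_1\in Z$.

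\medskip
\noindent\emph{Step 1: the direction coming from the past is smooth.}
Put $k=\lceil1.2q\rceil$. By (\ref{D2}), for $y\in Z$ we have
\[
|Df^{-k}(y)\xi^-_n(y)|\leq e^{-\lambda k+O(n)}.
\]
Let $e^0=Df^{-k}(y_1)\xi_n^-(y_1)$, and define $e(y)=Df^k(f^{-k}y)\,e^0$. Apply lemma \ref{crude} to $F_i=f^{-1}$ and $G_i=(DF_i)^{-1}$, with $Q=e^{O(n)}$ and $R=e^{\mu k+O(n)}$. The resulting length $\rho$ is much larger than $I_0$. So, on the segment concentric with $I_0$ and three times as long,
\begin{equation}\label{past}
|\partial_v^pe|\leq e^{p(\mu k+O(n))},\qquad1\leq p\leq5 .
\end{equation}
In particular $|e|\asymp1$ there.

For $y\in Z\cap I_0$, the map $Df^{-k}(y)$ sends both $e(y)$ and $\xi_n^-(y)$ to vectors of length at most $e^{-\lambda k+O(n)}$. By the bound for $\Lambda^2$ in (\ref{D2}),
\[
|e(y)\wedge\xi^-_n(y)|\leq e^{-(\lambda+\mu)k+O(n)}.
\]
The definition of $Z_n$ then gives the same bound for $|\langle e(y),\xi_n^+(y)\rangle_*|$. We conclude that
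\begin{equation}\label{aligned}
|v\wedge e(y)|\geq c,\qquad\frac{|Df^n(y)e(y)|}{|Df^n(y)v|}\leq e^{-(\lambda+\mu)k+O(n)}\qquad(y\in Z\cap I_0).
\end{equation}

\medskip
\noindent\emph{Step 2: good times.}
For $y\in Z\cap I_0$ put $v_t=Df^t(y)v$ and
\[
d_t=\log J(f^ty)+\beta_t-\log\big(|v_{t+1}|_*/|v_t|_*\big).
\]
Then $d_t\geq\beta_t/2$ and $\sum_{t<n}d_t\leq\kappa n+C$. A time $T\leq n$ is \emph{good} for $y$ if the average of $d_t$ is at most $1/10$ on every interval $[i,T)$ and $[T,j)$ contained in $[0,n)$. By lemma \ref{pliss}, at most $C\kappa n$ times are not good.

Let $T$ be good, with $10\ell\leq T<n-10\ell$. The orbit avoids $B$ at the times $|t-T|\leq10\ell$, because $d_t\geq2\ell$ on $B$. Since $d_T\leq1/10$, the vector $v_T$ makes an angle at least $\pi/4$ with $E^s$.

Put $\nu_t=v_t\wedge Df^t(y)e(y)$ and $\Xi_t=|\nu_t|/|v_t|^2$. Let $i\leq t$ lie on the same side of $T$, and let $h$ be the larger of their distances to $T$. Then $\sum_{i\leq l<t}\beta_l=O(h)$, and
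\begin{equation}\label{good}
\frac{|v_t|}{|v_i|}\asymp e^{\lambda(t-i)+O(h)},\qquad
\frac{|\nu_t|}{|\nu_i|}\asymp e^{(\lambda-\mu)(t-i)+O(h)},\qquad
\frac{\Xi_t}{\Xi_i}\asymp e^{-(\lambda+\mu)(t-i)+O(h)} .
\end{equation}
The first two upper bounds also hold for $\prod\|A_l\|$ and $\prod\|\Lambda^2A_l\|$, by (G2). The first lower bound follows from the definition of a good time. For the second, $|\nu_t|/|v_t|$ is the distance from $Df^te$ to $\R v_t$, so it decreases by a factor at most $\prod\|A_l^{-1}\|$. The third estimate follows from the first two.

\medskip
\noindent\emph{Step 3: scales.}
Divide $I_0$ into $b$ equal children, divide each of them in the same way, and so on. Let $l_p$ be the length of the intervals of generation $p$, measured in multiples of $v$. We use the generations $0\leq p<P:=\lfloor\lambda q/(10\log b)\rfloor$. Let $T(y,p)$ be the first time with $l_p|v_t|\geq r$. Since $\log|v_t|=\lambda t+O(n)$,
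\[
0.99\,q\leq T(y,p)\leq1.11\,q .
\]
Let $Z(p)$ be the set of $y\in Z\cap I_0$ for which $T(y,p)$ is good. A given time $T$ equals $T(y,p)$ for at most $C+\beta_{T-1}$ values of $p$. Hence each $y\in Z\cap I_0$ lies in $Z(p)$ for all but $C\kappa n$ values of $p$.

\medskip
\noindent\emph{Claim.} For suitable $r$, $b$ and $\U$, every interval $I$ of generation $p<P$ has a child disjoint from $Z(p)$.

\medskip
The claim implies the proposition. Mark one such child in each interval. A point of $Z\cap I_0$ falls in a marked child at most $C\kappa n$ times, and this is at most $P/(2b)$ if $\kappa$ is small. For a uniformly distributed point of $I_0$, these $P$ events are independent and have probability $1/b$. By Chernoff's inequality, $Z$ has relative measure at most $e^{-P/(8b)}$ in $I_0$.

It remains to prove the claim. Suppose that $Z(p)$ meets every child of $I$. Fix $y_0\in Z(p)\cap I$ and put $T=T(y_0,p)$.

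\medskip
\noindent\emph{Step 4: the image of $I$ has bounded geometry.}
Let $F_t=f$ for $t<T-\ell$, and $F_t=g$ for $t\geq T-\ell$. For $t\leq T$, the derivatives of $F_t$ up to order $6$ are at most $Ce^{T-t}$. The mixed orbit of $y_0$ is its $f$-orbit up to time $T$.

Let $\sigma_0(u)=y_0+ul_pv$ for $u\in[-1,1]$, and $e_0=e\circ\sigma_0$. The segment $I$ corresponds to a parameter interval of length one. Put
\[
\sigma_{t+1}=F_t\circ\sigma_t,\quad M_t=DF_t\circ\sigma_t,\quad e_{t+1}=M_te_t,\quad\nu_t=\sigma_t'\wedge e_t,\quad w_t=w(\sigma_t',e_t).
\]
From now on $\nu_t$ and $\Xi_t=|\nu_t|/|\sigma_t'|^2$ refer to this normalization. Write $L_t=|\sigma_t'(0)|$ and $\Xi=\Xi_T(0)$. We have $r\leq L_T\leq Cr$.

Put $\theta_t=e^{-\lambda(T-t)/3}$. We show that, if $r$ is small,
\begin{equation}\label{slow}
\|X_t-X_t(0)\|_{\theta_t}\leq|X_t(0)|/10\qquad\text{for }t\leq T\text{ and }X=\sigma'\text{ or }X=\nu.
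\end{equation}
Suppose that this holds for $\sigma_i'$ with $i<t$. By (\ref{good}), $L_i\leq Cre^{-(\lambda-O(1))(T-i)}$. So (\ref{chain}) gives
\[
\|M_i-M_i(0)\|_{\theta_i}\leq Cr\,e^{-(2\lambda/3-O(1))(T-i)},
\]
and the same bound holds for $\Lambda^2M_i$. In both cases, (\ref{good}) gives $P_{i,t}|X_i(0)|\leq Ce^{O(T-i)}|X_t(0)|$. Thus the sum in (\ref{duhamel}), with $\theta=\theta_t$, is at most $Cr|X_t(0)|$.

For $X=\sigma'$ the initial term of (\ref{duhamel}) vanishes. For $X=\nu$, we use (\ref{past}) and $\mu k\leq0.61\lambda T$ to obtain $|e_0^{(j)}|\leq e^{-0.38j\lambda T}$ for $1\leq j\leq5$. By (\ref{aligned}), $\|\nu_0-\nu_0(0)\|_{\theta_0}\leq Ce^{-0.04\lambda T}|\nu_0(0)|$. The initial term is therefore $o(1)|\nu_t(0)|$. This proves (\ref{slow}), and fixes $r$.

By (\ref{shear}), (\ref{slow}) and (\ref{good}), for $t<T$,
\[
\|w_{t+1}-w_t\|_{\theta_t}\leq Ce^{(\lambda+\mu+O(1))(T-t)}\,\Xi,\qquad\|w_0\|_{\theta_0}\leq Ce^{(\lambda+\mu+O(1))T}\,\Xi .
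\]
Now $\theta_t^5=e^{-5\lambda(T-t)/3}$ and $\lambda+\mu\leq3\lambda/2$. Summing over $t$, we obtain
\begin{equation}\label{fifth}
|w_T^{(5)}|\leq C\,\Xi .
\end{equation}

Consider the vector field along $\sigma_T$ given by
\[
E=\frac{e_T}{\Xi L_T}=\frac{w_T}{\Xi}\,\frac{\sigma_T'}{L_T}+N,\qquad N\perp\sigma_T'.
\]
The field $N$ is determined by $\nu_T$ and $\sigma'_T$. By (\ref{slow}), it has $C^5$-norm at most $C$, and $|N|\geq1/2$. Also, $\sigma_T'$ has $C^5$-norm at most $C$, has length at least $r/2$ and is uniformly transverse to $E^s$.

\medskip
\noindent\emph{Step 5: the field $E$ is almost tangent to $E^s$ at the points of $Z(p)$.}
Let $y=\sigma_0(u)\in Z(p)\cap I$ and $T'=T(y,p)$. Up to time $T-\ell$ the mixed orbit of $y$ is its $f$-orbit, and $|\sigma_t'(u)|\leq2L_t<r$. Hence $T'>T-\ell$. Estimating $|\sigma'_{T-\ell}(u)|\asymp L_{T-\ell}$ by (\ref{good}), first at $y$ and then at $y_0$, gives $T'\leq T+\ell$. Since $T'$ is good, the $f$-orbit of $y$ avoids $B$ from time $T-\ell$ to time $t:=T+8\ell$. So it agrees with the mixed orbit up to time $t$.

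After time $t$, continue $w_i$ and $\Xi_i$ along the $f$-orbit of $y$. By (\ref{aligned}) and (\ref{good}),
\[
|w_n|\leq e^{-(\lambda+\mu)(k-T)+O(n)}\,\Xi=o(1)\,\Xi ,
\]
because $k-T\geq0.09q$. By (G2) and (\ref{slow}), $\Xi_{T'}\leq Ce^{2\lambda\ell}\,\Xi$. Apply (\ref{shear}) and (\ref{good}) to the right of the good time $T'$. Since $t-T'\geq7\ell$, we get
\[
|w_t|+\Xi_t\leq|w_n|+Ce^{-6\lambda\ell}\,\Xi_{T'}=o(1)\,\Xi .
\]
Let $\pi$ be the projection to $E^u$ along $E^s$. It commutes with $Dg$, so at the parameter $u$
\[
\frac{|\pi e_T|}{|\pi\sigma_T'|}=\frac{|\pi e_t|}{|\pi\sigma_t'|}\leq C\frac{|e_t|}{|\sigma_t'|}\leq C(|w_t|+\Xi_t)=o(1)\,\Xi .
\]
That is, $|\pi E(u)|=o(1)$.

In particular, $|w_T(u)|\leq C\Xi$ at these parameters. They meet every child of $I$ and $b\geq20$, so five of them are at mutual distance at least $1/10$. By polynomial interpolation and (\ref{fifth}), $w_T/\Xi$ has $C^5$-norm at most $C$. Thus $\sigma_T$ and $E$ satisfy the hypothesis of lemma \ref{hole}, with a constant $C_0$ that does not depend on $b$ or $\kappa$. Take $b$ and $\U$ from that lemma. For $\delta$ small, each child contains a parameter where $\mathrm{dist}(E,E^s)\leq1/b$. This contradiction proves the claim.
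\end{proof}

\subsection{The average defect is small}

Fix $\U$ and $\kappa$ from proposition \ref{tangency}. Let $\Theta(x)$ be the supremum of the integers $k\geq1000\ell$ with $x\in Z_k$, and let it be $0$ if there are none. Then $\int\Theta\,dm=o(1)$.

For a point $x$ and $n\geq1$, consider the times in $[0,n]$ that have a good past or a good future:
\begin{align*}
\mathcal L&=\{t:\Delta(i,t)\leq\kappa(t-i)\text{ for all }i\in[0,t]\},\\
\mathcal R&=\{t:\Delta(t,j)\leq\kappa(j-t)/8\text{ for all }j\in[t,n]\}.
\end{align*}
Let $\mathcal N=[0,n]\setminus(\mathcal L\cup\mathcal R)$, and let $V$ be the number of $t\in[0,n)$ with $f^t(x)\in B'$. The next lemma says that, up to small errors, only the times that are bad on both sides create defect.

\begin{lemma}\label{count}
$\displaystyle\Delta(0,n)\leq C\,\#\mathcal N+C\ell V+C\sum_{t<n}\Theta(f^tx)+o(1)\,n$.
\end{lemma}

\begin{proof}
Let $t\in\mathcal L$ with $f^t(x)\notin B'$. By (\ref{D1}), the orbit avoids $B$ at the times in $[t-\ell,t)\cap[0,n]$. By lemma \ref{angle}, for every $i\in[0,t)$ the most expanded image direction of $A_{i,t}$ is within $o(1)$ of $E^u$. Therefore $\Delta(i,t+1)-\Delta(i,t)=o(1)$. Adding up the increments of $\Delta(0,\cdot)$ gives
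\begin{equation}\label{first}
\Delta(0,n)\leq C\,\#([0,n]\setminus\mathcal L)+C\ell V+o(1)\,n .
\end{equation}
It also follows that $t+1\in\mathcal L$ if $t<n$. Call \emph{gap} a maximal non-empty interval $(a,a')$ of $[0,n]\setminus\mathcal L$. Then $a\in\mathcal L$ and $f^a(x)\in B'$, so there are at most $V$ gaps.

Let us bound the length of a gap. Let $a''$ be the first element of $\mathcal R$ after $a$. If $a''\geq a'$, the gap is contained in $\mathcal N$. Otherwise $(a,a'')\subset\mathcal N$, and we put
\[
H=\sum_{a\leq t<a''}(C+2\beta_t),\qquad k=1+\max\big\{\lceil8H/\kappa\rceil,\ 1000\ell,\ \Theta(f^ax)\big\}.
\]
We may assume that $k$ is finite. We will show that $a'-a\leq Ck$. This gives the lemma by (\ref{first}), since the sum of the numbers $H$ over the gaps is at most $C\#\mathcal N+C\ell V$.

Let $a+k\leq t\leq n$. As $a''\in\mathcal R$,
\begin{equation}\label{after}
\Delta(a,t)\leq H+\kappa(t-a)/8\leq\kappa(t-a)/4 .
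\end{equation}
We claim that for every $i\in[0,a]$
\begin{equation}\label{across}
\Delta(i,t)\leq\Delta(i,a)+\Delta(a,t)+Ck .
\end{equation}
If $a-i<k$, add the steps of $[i,a)$ one by one. The sum of their $\beta_l$ is at most $2\kappa k$, so (\ref{across}) holds. If $a-i\geq k$, then $f^a(x)$ satisfies the first two conditions in the definition of $Z_k$, and does not belong to $Z_k$. So $|\langle\xi_k^-,\xi_k^+\rangle_*|>e^{-\lambda k/4}$ at this point. By lemma \ref{angle}, $|\langle\xi^-_{a-i},\xi^+_{t-a}\rangle_*|\geq\frac12e^{-\lambda k/4}$, and (\ref{junction}) gives (\ref{across}).

Let $k'=C_1k$ with $C_1$ a large integer. If $a+k'>n$, we are done. Otherwise, by (\ref{after}) and lemma \ref{pliss}, there is $t\in[a+k'/2,a+k']$ such that $\Delta(i,t)\leq\kappa(t-i)$ for all $i\in[a,t]$. For $i<a$, (\ref{after}) and (\ref{across}) give
\[
\Delta(i,t)\leq\kappa(a-i)+\kappa(t-a)/4+Ck\leq\kappa(t-i),
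\]
if $C_1$ is large enough. Thus $t\in\mathcal L$, and $a'-a\leq k'$.
\end{proof}

\begin{proposition}\label{small}
The average defect $\mathfrak d_n=\frac1n\int\Delta(0,n)\,dm$ satisfies $\sup_n\mathfrak d_n=o(1)$.
\end{proposition}

\begin{proof}
Put $p_t^\pm=m(D^\pm(\kappa/16,t))$. By lemma \ref{pliss} and the invariance of $m$,
\begin{equation}\label{weak}
\sum_{t=0}^np_t^\pm\leq\frac{16}{\kappa}\,n\,\mathfrak d_n .
\end{equation}
If $t\in\mathcal N$, then $f^t(x)\in D^-(\kappa/8,t)\cap D^+(\kappa/8,n-t)$. By corollary \ref{product}, this has probability at most $Cp_t^-p^+_{n-t}+o(1)$. The first factor is non-decreasing in $t$ and the second is non-increasing. Chebyshev's sum inequality and (\ref{weak}) give
\[
\int\#\mathcal N\,dm\leq Cn\,\mathfrak d_n^2+o(1)\,n.
\]
Integrating lemma \ref{count}, we find a constant $C_2$ such that
\begin{equation}\label{quadratic}
\mathfrak d_n\leq C_2\,\mathfrak d_n^2+o(1)\qquad\text{for every }n .
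\end{equation}
So $\mathfrak d_n\leq1/(2C_2)$ implies $\mathfrak d_n=o(1)$.

We have $|\mathfrak d_{n+1}-\mathfrak d_n|\leq C/n$. Fix $n_0$ with $C/n_0<1/(4C_2)$. The defect vanishes on orbit segments that avoid $B'$, so $\mathfrak d_n\leq C(n_0+\ell)m(B')=o(1)$ for $n\leq n_0$. If $n\geq n_0$ and $\mathfrak d_n\leq1/(4C_2)$, then $\mathfrak d_{n+1}\leq1/(2C_2)$. By (\ref{quadratic}), $\mathfrak d_{n+1}$ is bounded by a quantity $o(1)$ that does not depend on $n$, and in particular by $1/(4C_2)$. We conclude by induction.
\end{proof}

\subsection{The Bernoulli component}

Let $G$ be the set of Oseledets regular points $x\in\Omega$ with the following two properties.
\begin{itemize}
\item For all $j\geq0$, $\Delta(0,j)\leq\kappa j$ and $\Delta(-j,0)\leq\kappa j$.
\item For every $k\geq1$ and every continuous function, the forward and backward Birkhoff averages of $x$ under $f^k$ exist and are equal.
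\end{itemize}
By (\ref{weak}) and proposition \ref{small}, $m(G)=1-o(1)$. By (\ref{D2}), the exponents $\lambda_1\geq\lambda_2\geq\cdots$ of a point of $G$ satisfy $\lambda_1\geq\lambda-2$ and $\lambda_1+\lambda_2\leq\lambda-\mu+2$. Hence $\lambda_1>0>\lambda_2$.

Call two points of $G$ equivalent if they have the same Birkhoff averages for every $f^k$. By proposition \ref{charts}, two points of $G$ in the same vertical plaque are forward asymptotic. Two points of $G$ in the same horizontal plaque are backward asymptotic. In both cases they are equivalent.

In each chart, Fubini's theorem gives a vertical plaque in which $G$ has relative measure $1-o(1)$. The horizontal plaques through these points of $G$ show that one equivalence class fills the chart, up to measure $o(1)$. Every ball of radius $c$ lies in a chart and $\T^d$ is connected. So a single class $\Gamma$ has measure $1-o(1)$.

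For each $k$, the set $\Gamma$ lies in one ergodic component of $f^k$. This component has measure larger than $1/2$, so it is $f$-invariant. It therefore coincides with the ergodic component of $f$ that contains $\Gamma$. By theorem \ref{pesin}, $f$ is Bernoulli on this component. Moreover, by Pesin's formula,
\[
h_m(f)\geq\int\lambda_1\,dm=\int(\log J+\beta)\,dm-\lim_n\mathfrak d_n\geq h_m(g)-o(1).
\]
Thus, if $\delta$ is small enough, every $2\delta$-deformation of every $g\in\U$ is $\eta$-Bernoulli and has entropy larger than $h_m(g)-\eta/2$.

Finally, let $f$ be as in theorem A, and write a nearby diffeomorphism as $f'=f\circ\psi$. If $\psi$ is $C^6$-close enough to the identity, then $g=g_0\circ\psi$ belongs to $\U$ and $h_m(g)=\int\log J\,dm>h_m(g_0)-\eta/2$. Moreover, $f'$ is a $2\delta$-deformation of $g$, with the set $\psi^{-1}(B)$ and the constant $2K$. This completes the proof of theorem A.

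\section{Proof of theorem B}

Write the points of $\T^d$ as $(\theta,x_d)\in\T^{d-1}\times\T$. The following proposition is proved in section \ref{example}.

\begin{proposition}\label{deformation}
Given $\delta>0$, for every small $\rho>0$ there is a smooth $\delta$-deformation $f$ of $g_0$ such that:
\begin{enumerate}
\item $f$ is the identity near $\{x_d=0\}$, and is isotopic to the identity relative to a neighborhood of this torus;
\item for $\rho/5\leq|x_d|\leq2\rho/5$ we have $f(\theta,x_d)=(\theta+\omega(x_d/\rho),x_d)$, where $\omega(t)=(t,t^2,\dots,t^{d-1})$.
\end{enumerate}
\end{proposition}

We may assume that $\eta<1/2$. Take $\delta$ from theorem A for $\eta/2$, and take $f$ as above with $\rho<1/10$. Cutting along $\{x_d=0\}$, we view $f$ as a diffeomorphism of $N=\T^{d-1}\times[0,1]$.

The torus $\T^{d-1}$ embeds as a hypersurface of $\R^d$, so $N$ embeds in the interior of a ball of $M$. By theorem \ref{moser}, we can choose this embedding with constant Jacobian and with $m(N)>1-\eta/2$. Each torus $\T^{d-1}\times\{y\}$ separates $M$.

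Fix an isotopy class. By the disc theorem, it contains a diffeomorphism that is the identity near the ball. By theorem \ref{moser}, applied to the complement of the ball, we may take it conservative. Replace it by $f$ on $N$. We obtain $F\in\Diff^\infty_m(M)$ in the same isotopy class.

Let $F'\in\Diff^\infty_m(M)$ be close to $F$. Its flux through the horizontal tori is zero, since they separate $M$. Theorem \ref{kam} applies in the two slabs of proposition \ref{deformation}, and gives a positive volume set of invariant tori in each one. On these tori the tangent exponents vanish. The remaining exponent vanishes because $F'$ preserves volume. This proves item 2, and excludes a dominated splitting.

Choose one invariant torus in each slab. They bound an invariant region
\[
X\subset N'=\T^{d-1}\times[\rho/6,1-\rho/6],
\]
which contains more than half of the volume of $N$.

Using a cut-off, extend the restriction of $F^{-1}\circ F'$ to a neighborhood of $N'$ to a diffeomorphism of $\T^d$ that is $C^\infty$-close to the identity. Its Jacobian is $1$ near $N'$, and has mean $1$ on the connected set $\T^d\setminus N'$. By theorem \ref{moser}, we can correct it outside $N'$ so that it becomes conservative. Composing with $f$, we obtain $f'\in\Diff^\infty_m(\T^d)$ that is close to $f$ and equal to $F'$ on $N'$.

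By theorem A, $f'$ has a Bernoulli component with non-zero exponents and of measure larger than $1-\eta/2$. It meets the invariant set $X$ in positive measure, so it is contained in $X$ up to a null set. It is therefore a Bernoulli component of $F'$, of measure larger than $(1-\eta/2)^2>1-\eta$. This proves theorem B.

\section{The example}\label{example}

\subsection{The Anosov diffeomorphism}

We prove proposition \ref{model}. Let $A\in SL(d,\Z)$ be the companion matrix of $X^d-nX^{d-1}+(-1)^d$, with $n$ large. The substitution $X=n^{-1/(d-1)}Y$ shows that $d-1$ roots are simple and have modulus $(1+o(1))n^{-1/(d-1)}$, as $n\to\infty$. The remaining root is real and equals $n+o(1)$. Call it $e^\lambda$.

Choose an inner product for which $A$ is normal, and let $v^u$ be a unit expanding eigenvector. Then $A$ satisfies (G1) and (G2), and so does any diffeomorphism $C^1$-close enough to it. We perturb $A$ to obtain (G3).

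Use coordinates $(t,y)\in\R v^u\oplus(v^u)^\perp$ near the fixed point $0$, and let $U=I\times D$ be a small closed product of balls centered at $0$. Choose homoclinic points $p_1,\dots,p_{d-1}$ on distinct orbits, outside $U$ and outside $\{x_d=0\}$. Choose $k_i$ such that $z_i=A^{-k_i}p_i\in I\times\{0\}$. Take small linear forms $\alpha_i$ that vanish on $v^u$ and such that the forms $\alpha_i\circ A^{k_i}$ are a basis of the dual of $(v^u)^\perp$.

By the conservative version of Franks' lemma \cite{bdp}, there is a smooth conservative diffeomorphism $\psi$, $C^1$-close to the identity, with
\[
\psi(p_i)=p_i,\qquad D\psi(p_i)=\mathrm{id}+v^u\otimes\alpha_i,
\]
which is supported in arbitrarily small balls around the $p_i$. We take these balls disjoint from $U$, from $\{x_d=0\}$ and from all the other points of the chosen orbits. Put $g_0=A\circ\psi$. The stable space of $g_0$ at $z_i$ is
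\[
E^s(z_i)=\{y-e^{-\lambda k_i}\alpha_i(A^{k_i}y)\,v^u:\ y\perp v^u\}.
\]
Therefore no non-zero vector of $(v^u)^\perp$ belongs to all the spaces $E^s(z_i)$.

Suppose that a curve $\sigma$ and a field $E$ contradict (G3). The stable manifold of $0$ is dense, so $\sigma$ crosses it. After iterating, restricting and changing the parameter, we may assume that $\sigma(t)=(t,y(t))$ near $t=0$, with $y(0)$ in the interior of $D$. Write $E(t)=(a(t),Y(t))$. We have $a(0)=0$ and $Y(0)\neq0$.

Fix $t\in I$ and let $k$ be large. The point $\sigma(e^{-\lambda k}t)$ stays in $U$ for $k$ steps, and its $k$-th iterate tends to $(t,0)$. The $k$-th image of $E$ at this point is
\[
\big(a'(0)\,t,\ A^kY(0)\big)+\text{an error of size at most a constant times }e^{-\lambda k}.
\]
This vector lies in $E^s$, which is transverse to $v^u$, and $A^kY(0)\to0$. Hence $a'(0)=0$.

On the other hand, $|A^kY(0)|\geq e^{-(\mu+1)k}|Y(0)|$, and this is much larger than the error because $\mu\leq\lambda/2$. Let $Y_*$ be an accumulation point of $A^kY(0)/|A^kY(0)|$. By continuity, $(0,Y_*)\in E^s(t,0)$ for every $t\in I$. This contradicts the choice of the $z_i$, and proves (G3).

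\subsection{The deformation}

We prove proposition \ref{deformation}. Say that a family of conservative diffeomorphisms depending on $\rho$ \emph{imitates} a linear automorphism if:
\begin{itemize}
\item each one equals the automorphism outside the $C\rho$-neighborhood of a fixed finite union of subtori of codimension one;
\item each one is the identity on $\{|x_d|\leq\rho/2\}$, and is isotopic to the identity relative to this slab;
\item their derivatives up to order $6$, and those of their inverses, are at most $\rho^{-C}$.
\end{itemize}
A product of automorphisms that can be imitated can also be imitated. The group $SL(d,\Z)$ is generated by the shears $x_i\mapsto x_i\pm x_j$, with $i<d$ and $j\neq i$, together with the quarter turn $(x_1,x_d)\mapsto(-x_d,x_1)$ and its inverse. So it suffices to imitate these.

For a shear, take smooth functions $\chi,\tilde\chi:\T\to\R$ with $\chi(x)=x$ and $\tilde\chi(x)=1$ on $[\rho,1-\rho]$, and $\tilde\chi=0$ on $[-\rho/2,\rho/2]$. We can bound their derivatives of order $p$ by $C\rho^{-p}$. The map $x_i\mapsto x_i\pm\chi(x_j)\tilde\chi(x_d)$ has the required properties.

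For the quarter turn we rotate the inside of a square, as is done in Anosov--Katok constructions \cite{ak}. Put $z=(x_1-\frac12,x_d-\frac12)\in[-\frac12,\frac12]^2$ and $\|z\|_k=(z_1^k+z_2^k)^{1/k}$, where $k$ is an even integer in $[1/\rho,2/\rho]$. Let $a(z)$ be the area of the ball of radius $\|z\|_k$ for this norm. Let $\phi(z)\in\R/\Z$ be the fraction of that area which lies between the positive axis and the ray through $z$. The coordinates $(a,\phi)$ preserve area, and by symmetry the quarter turn is $\phi\mapsto\phi+1/4$.

Take a cut-off $\tau$ equal to $1$ on $[0,\frac12-2\rho]$ and to $0$ on $[\frac12-\rho,\infty)$, and consider
\[
(a,\phi)\mapsto\big(a,\ \phi+\tau(\|z\|_k)/4\big).
\]
This map is the quarter turn on the square $\|z\|_\infty\leq\frac12-3\rho$, and the identity for $\|z\|_\infty\geq\frac12-\rho$. On $\{\|z\|_k\geq1/4\}$, the derivatives of $\|z\|_k$ are bounded by powers of $k$. The function $\phi$ depends only on the polar angle $\vartheta$, and its derivative is proportional to $\|(\cos\vartheta,\sin\vartheta)\|_k^{-2}$, which is bounded above and below. So the derivatives of the map and of its inverse are bounded by powers of $1/\rho$. Multiplying $\tau$ by a parameter in $[0,1]$ gives the isotopy.

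Let $A_\rho$ imitate $A$. Let $\omega:\R\to\R^{d-1}$ be a smooth function, supported in $\{1/10\leq|t|\leq1/2\}$ and equal to $(t,\dots,t^{d-1})$ for $1/5\leq|t|\leq2/5$. Put
\[
S_\rho(\theta,x_d)=(\theta+\omega(x_d/\rho),x_d),\qquad f=A_\rho\circ\psi\circ S_\rho .
\]
For small $\rho$, both items of proposition \ref{deformation} hold. The map $f$ coincides with $g_0=A\circ\psi$ outside the $C\rho$-neighborhood $B$ of a fixed finite union of compact hypersurfaces, and we can take $K=\rho^{-C}$. Hence
\[
m(B')\log K\leq C\rho\log(1/\rho),
\]
which is smaller than $\delta$ when $\rho$ is small. This proves the proposition.

As in the example of \cite{obata}, the deformation is not local, since $B$ has small volume but large diameter. Here it destroys every dominated splitting, and it changes the homotopy class.

\end{document}
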